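\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}

\begin{document}

\title{Global dispersion for large solutions of 1D defocusing dispersive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim and Tataru conjectured that small solutions of one dimensional dispersive equations with a defocusing cubic nonlinearity satisfy global $L^6$ and bilinear $L^2$ bounds, with no localization of the data. We prove such bounds for \emph{all finite energy solutions} of the cubic Klein--Gordon equation. In particular every such solution decays uniformly. We also show that the $H^2$ norm stays bounded for data of any size.

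The main step is an interaction Morawetz estimate for the Klein--Gordon equation on the line. It is Lorentz invariant and holds for every defocusing power. We also obtain a large data estimate for Schr\"odinger type flows with a general strictly convex dispersion relation.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a cubic dispersive equation on the line with data in an unweighted Sobolev space, the long time behavior cannot be found by comparison with the linear flow. Ifrim and Tataru proposed that in the defocusing case the solutions nevertheless disperse.

\begin{conjecture}[\cite{IT1,IT-survey}]
If a dispersive flow on the line has a cubic defocusing nonlinearity, then small Sobolev data generate global solutions, which stay bounded in the norm of the data and obey global $L^6$ and bilinear $L^2$ estimates.
\end{conjecture}

This has been proved for semilinear Schr\"odinger flows \cite{IT1}, for quasilinear ones \cite{IT3}, for general dispersion relations \cite{IT4}, and in negative Sobolev spaces \cite{IMT}. These proofs are bootstrap arguments in which smallness is essential. Large data estimates of this kind are known for special equations. For the defocusing NLS they follow from an exact positivity in the interaction Morawetz identity \cite{PV,CGT}, or from scaling \cite{IT1}. A related monotonicity is available for the generalized KdV equation \cite{Tao,Dodson}.

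In this article we remove the smallness assumption for equations which have no scaling symmetry, are not completely integrable, and have no such exact positivity.

\subsection{Klein--Gordon problems in one space dimension}
Our main example is the real cubic Klein--Gordon equation
\begin{equation}\label{kg3}
u_{tt}-u_{xx}+u+u^3=0 .
\end{equation}
More generally, we consider
\begin{equation}\label{kg}
u_{tt}-u_{xx}+u+\nabla\Phi(u)=0,\qquad u:\R\times\R\to\R^n,
\end{equation}
where $\Phi\in C^2(\R^n)$ is defocusing in the sense that, for some $\gamma>0$,
\begin{equation}\label{defocus}
u\cdot\nabla\Phi(u)\geq(2+\gamma)\Phi(u)\geq0 .
\end{equation}
This includes the real or complex nonlinearity $|u|^{p-1}u$ for every $p>1$. The problem is globally well-posed in $H^1\times L^2$, and conserves the energy and the momentum
\[
\bE=\int\frac12(|u_t|^2+|u_x|^2+|u|^2)+\Phi(u)\,dx,\qquad \bP=\int u_t\cdot u_x\,dx .
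\]

For $p>5$ all finite energy solutions scatter, by a theorem of Nakanishi \cite{N}. See also \cite{IIO} for a nonlinearity which is quintic at the origin. The Morawetz estimate of \cite{N} carries a weight of size $|t|^{-1}$, so for lower powers it only gives decay in a time averaged sense. For \eqref{kg3}, small and localized data lead to modified scattering \cite{Delort,LS,HN}, and small odd solutions decay locally \cite{KMM}. For small non-localized data, extended lifespan bounds for quasilinear Klein--Gordon flows are proved in \cite{HIT}. Decay for the massless equation is studied in \cite{LT,WY}. We know of no earlier unweighted global space-time bound for general finite energy solutions of \eqref{kg3}.

\subsection{The main results}
For $h\in\R^2$ we write $u^h=u(\cdot+h)$ for the space-time translate of $u$. We use the null form
\[
Q(u,v)=u_t\otimes v_x-u_x\otimes v_t .
\]
A \emph{null rectangle} is a rectangle whose sides are parallel to the lines $x=\pm t$. Throughout, $C(\bE)$ stands for a quantity of the form $C(1+\bE)^C$.

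\begin{theorem}\label{t:main}
Every finite energy solution of \eqref{kg3} has the following properties:
\begin{enumerate}[label=(\roman*)]
\item Strichartz bound:
\begin{equation}\label{main-L6}
\|u\|_{L^6_{t,x}}^6\leq C(\bE)\,\bE^2 .
\end{equation}
\item Bilinear $L^2$ bound: for all null rectangles $\Pi$ of area $|\Pi|\geq1$,
\begin{equation}\label{main-bi}
\frac1{|\Pi|}\int_\Pi\|Q(u,u^h)\|_{L^2_{t,x}}^2\,dh\lesssim\bE^2 .
\end{equation}
\item Uniform decay: $\|u(t)\|_{L^\infty}\to0$ as $t\to\pm\infty$.
\item Uniform $H^2$ bound: if the data is in $H^2\times H^1$, then
\begin{equation}\label{main-H2}
\sup_{t\in\R}\|(u,u_t)(t)\|_{H^2\times H^1}\lesssim\|(u,u_t)(0)\|_{H^2\times H^1}+C(\bE).
\end{equation}
\end{enumerate}
\end{theorem}

For data of size $\epsilon\ll1$ the $L^6$ norm is $O(\epsilon^{2/3})$ and the bilinear norm is $O(\epsilon^2)$, as in \cite{IT1}. The symbol of $Q$ vanishes exactly when two waves have the same group velocity, so \eqref{main-bi} is a transversality estimate. By Minkowski's inequality it bounds $Q(m_1(D)u,m_2(D)u^h)$ in $L^2_{t,x}$ uniformly in $h$, for any $m_1,m_2\in C_c^\infty(\R^2)$.

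Parts (ii) and (iii) are special cases of our second theorem, on which the other two parts also rely.

\begin{theorem}\label{t:morawetz}
Assume \eqref{defocus}, and let $u$ be a finite energy solution of \eqref{kg}.
\begin{enumerate}[label=(\roman*)]
\item Interaction Morawetz bound: for all null rectangles with $|\Pi|\geq1$,
\begin{equation}\label{IM}
\frac1{|\Pi|}\int_\Pi\iint|Q(u,u^h)|^2+|u|^2\Phi(u^h)\,dx\,dt\,dh\lesssim_\gamma\bE^2-\bP^2 .
\end{equation}
\item Uniform decay: if $\Phi>0$ away from $0$, then $\|u(t)\|_{L^\infty}\to0$ as $t\to\pm\infty$.
\item Strichartz bounds: if $\nabla\Phi(u)=|u|^{p-1}u$ with $p>1$, then for every $q>p+3$,
\begin{equation}\label{Lq}
\|u\|_{L^q_{t,x}}^q\leq C(\bE)\,\bE^2,
\end{equation}
with constants depending on $p$ and $q$.
\end{enumerate}
\end{theorem}

The bound \eqref{IM} is the relativistic counterpart of the estimates in \cite{PV,CGT}. Its right side is the square of the invariant mass, and the class of rectangles is invariant under translations and Lorentz boosts.

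Our last result concerns flows with phase rotation symmetry,
\begin{equation}\label{gen}
iu_t=\lambda(D)u+|u|^{p-1}u,\qquad p=3,5,7,\dots
\end{equation}
Here $\lambda$ is real, $\lambda''$ has at most polynomial growth, and
\begin{equation}\label{convex}
\lambda''>0,\qquad|\partial^j\lambda''|\leq C_j\lambda''\quad\text{for all }j\geq1 .
\end{equation}
Examples are $\la\xi\ra^s$ with $s\geq1$, and $\xi^2+\xi^4$. Let $Q_\lambda(u,\bar v)$ be the bilinear form with symbol
\[
(\xi-\eta)\Big(\frac{\lambda'(\xi)-\lambda'(\eta)}{\xi-\eta}\Big)^{1/2},
\]
and let $u=\sum_{k\in\Z}u_k$ be a smooth decomposition into unit frequency intervals.

\begin{theorem}\label{t:general}
Assume \eqref{convex}. Then every solution $u\in C(I;H^\infty)$ of \eqref{gen} satisfies
\begin{equation}\label{gen-bd}
\sum_{k\in\Z}\|u_k\|_{L^{p+3}_{t,x}}^{p+3}
+\sup_{h_0\in\R}\int_{h_0}^{h_0+1}\|Q_\lambda(u(\cdot+h),\bar u)\|_{L^2_{t,x}}^2\,dh
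\lesssim_{\lambda,p}\|u\|_{L^\infty_tL^2_x}^2\|u\|_{L^\infty_tH^{1/2}_x}^2,
\end{equation}
uniformly in the time interval $I$.
\end{theorem}

Subtracting an affine function from $\lambda$, we may assume that $1+\lambda\gtrsim\la\xi\ra$. Thus the right side of \eqref{gen-bd} is controlled by the conserved mass and energy. If $1+\lambda\gtrsim\la\xi\ra^s$ for some $s>1$, these also control the $L^\infty$ norm, and the solutions are global.

Unlike \cite{IT1,IT4}, we use exact conservation laws, so we do not allow general trilinear symbols. We also do not identify an asymptotic profile for the solutions.

\bigskip

The proofs combine the following ideas.

\medskip

\emph{1. Determinants of density-flux pairs.} Two conservation laws on the line control the space-time integral of their determinant. This classical fact \cite{Tartar,Serre} is the one dimensional form of the interaction Morawetz identity of \cite{CKSTT}. For the energy and momentum of \eqref{kg} the determinant has no sign.

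\medskip

\emph{2. Space-time averaging.} We average the densities over a null rectangle of large but fixed area. The virial identity, used as in \cite{Morawetz,N}, then makes the determinant positive except for one term. Bilinear estimates between a solution and its translates already play an important role in \cite{IT1}.

\medskip

\emph{3. The local rest frame.} The remaining term is the Minkowski square of the gradient of the averaged potential energy. At each point we pass to the Lorentz frame in which the solution is locally at rest. There the spatial derivative has the good sign, and the conservation laws show that the time derivative is small compared to the positive terms. This is the main new observation.

\medskip

\emph{4. An approximate B\"acklund transform.} Up to quintic terms, \eqref{kg3} agrees with a sinh-Gordon equation. Imitating the classical B\"acklund transform of the latter \cite{RS}, we obtain high frequency conservation laws with sextic errors. These take the place of the corrected densities of \cite{IT1}.

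\subsection{An outline of the paper}
Section~\ref{s:prelim} introduces the conservation laws and the averages. The interaction Morawetz estimate is proved in Section~\ref{s:IM}, and the $L^q$ bounds in Section~\ref{s:Lq}. In Section~\ref{s:higher} we construct the almost conservation laws for the cubic problem, and derive a second interaction Morawetz inequality from them. This is used in Section~\ref{s:cubic} to complete the proof of Theorem~\ref{t:main}. The last section contains the proof of Theorem~\ref{t:general}.

\section{Notations and preliminaries}\label{s:prelim}

\subsection{Null coordinates and conservation laws}
We set $a=(t+x)/2$ and $b=(t-x)/2$, so that
\[
\partial_a=\partial_t+\partial_x,\qquad\partial_b=\partial_t-\partial_x,\qquad u_{ab}+u+\nabla\Phi(u)=0 .
\]
The subscripts $a,b$ always denote derivatives. Unless indicated otherwise, double integrals are over space-time. Let
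\[
A=|u_a|^2,\qquad B=|u_b|^2,\qquad W=|u|^2+2\Phi,\qquad G=u\cdot\nabla\Phi-2\Phi\geq\gamma\Phi .
\]
Multiplying the equation by $u_a$, $u_b$ and $u$ gives
\begin{equation}\label{cons}
A_b+W_a=0,\qquad B_a+W_b=0,
\end{equation}
\begin{equation}\label{virial}
u_a\cdot u_b=W+G+\tfrac12(|u|^2)_{ab}.
\end{equation}
The conserved quantities associated to \eqref{cons} are
\begin{equation}\label{charges}
\int A+W\,dx=2(\bE+\bP),\qquad\int B+W\,dx=2(\bE-\bP).
\end{equation}
Integrating \eqref{cons} on one side of a null line, and using Sobolev embedding, we get
\begin{equation}\label{flux}
\sup_b\int A\,da+\sup_a\int B\,db+\|u\|_{L^\infty}^2\lesssim\bE .
\end{equation}
In particular $u$ is H\"older continuous of order $\frac12$ in space-time, with constant $O(\bE^{1/2})$. These computations are valid for $H^2$ solutions, and extend to finite energy solutions by approximation.

\subsection{Local averages}
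Fix an even function $\omega_0$ on $\R$, with integral $1$ and with compactly supported Fourier transform, such that
\[
\omega_0(s)\approx\la s\ra^{-10},\qquad|\partial^j\omega_0|\lesssim_j\omega_0 .
\]
It is obtained by convolving $\la s\ra^{-10}$ with a nonnegative even Schwartz function of compact spectrum. Given $\ell,\ell'>0$, we define
\[
\omega(a,b)=\frac1{\ell\ell'}\,\omega_0\Big(\frac a\ell\Big)\omega_0\Big(\frac b{\ell'}\Big),\qquad K=\ell\ell',
\]
and we write
\[
[g]=\omega*g,\qquad|g|_\omega=[|g|^2]^{1/2}.
\]
The area $K$ will be large, but the ratio $\ell/\ell'$ is arbitrary. We use three properties of these averages.

\begin{enumerate}[label=(A\arabic*)]
\item $\ell\,|[g]_a|+\ell'\,|[g]_b|\lesssim[|g|]$.
\item If $g\geq0$, a translation by $(a,b)$ changes $[g]$ at most by a factor $C\la a/\ell\ra^{10}\la b/\ell'\ra^{10}$.
\item $[g]=\kappa*[g]$, where $\kappa$ is a fixed Schwartz function rescaled in the same way as $\omega$.
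\end{enumerate}

\subsection{Time weights}
To work with finite integrals we use
\[
\chi(t)=\la t/T\ra^{-4},\qquad\chi_1(t)=T^{-1}\la t/T\ra^{-5},\qquad T\geq\ell+\ell' .
\]
Then $|\chi'|\lesssim\chi_1$. Convolution with $\omega$, or with any normalized rapidly decaying kernel on the scales $\ell,\ell'$, is bounded on $L^q(\chi\,dx\,dt)$ and on $L^q(\chi_1\,dx\,dt)$, uniformly in $\ell$, $\ell'$ and $T$.

\section{Interaction Morawetz identities}\label{s:IM}

\subsection{The interaction functional}
Consider two balance laws
\begin{equation}\label{balance}
\partial_b\mathcal A+\partial_a\mathcal W_1=\sigma_1,\qquad\partial_a\mathcal B+\partial_b\mathcal W_2=\sigma_2,
\end{equation}
whose terms are integrable in $x$. Their averaged densities and their determinant are
\[
\rho_1=[\mathcal A+\mathcal W_1],\qquad\rho_2=[\mathcal B+\mathcal W_2],\qquad
\Delta=[\mathcal A][\mathcal B]-[\mathcal W_1][\mathcal W_2].
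\]
The corresponding fluxes are $J_1=[\mathcal W_1-\mathcal A]$ and $J_2=[\mathcal B-\mathcal W_2]$, and $\rho_1J_2-\rho_2J_1=2\Delta$. Hence the functional
\[
\bI(t)=\iint_{x<x'}\rho_1(t,x)\rho_2(t,x')\,dx\,dx'
\]
satisfies
\[
\frac{d\bI}{dt}=2\int\Delta\,dx+\iint_{x<x'}[\sigma_1](x)\rho_2(x')+\rho_1(x)[\sigma_2](x')\,dx\,dx' .
\]
Let $m_j(t)=\|\rho_j(t)\|_{L^1_x}$. In all our applications $\chi\Delta$ is integrable and $m_1m_2=O(\la t\ra^2)$. Integrating against $\chi$ then gives
\begin{equation}\label{divcurl}
\Big|\iint\chi\Delta\Big|\lesssim\int\chi_1m_1m_2+\chi\big(m_1\|[\sigma_2]\|_{L^1_x}+m_2\|[\sigma_1]\|_{L^1_x}\big)\,dt .
\end{equation}

\subsection{The local rest frame}
Lower bounds for $\Delta$ will come from the next lemma. When $v=u_a$ and $w=u_b$, the number $k$ below describes the boost to the local rest frame.

\begin{lemma}\label{l:frame}
Let $v,w$ be vector valued functions with $0<|v|_\omega,|w|_\omega<\infty$, and let $Z\geq0$. Set
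\[
k=\frac{|v|_\omega}{|w|_\omega},\qquad D=|v|_\omega^2|w|_\omega^2-[v\cdot w]^2\geq 0,\qquad Y=[v\cdot w]-[Z],
\]
and $\cG^2=D+Y^2+(\ell Y_a)^2+(\ell'Y_b)^2$. Then at each point
\begin{equation}\label{align}
|w|_\omega\,|v-kw|_\omega\lesssim\cG,
\end{equation}
where $k$ is frozen at that point inside the average, and
\begin{equation}\label{align2}
\ell\,\big|[Z]_a-k[|w|^2]_a\big|+\ell'\,\big|[Z]_b-k^{-1}[|v|^2]_b\big|\lesssim\cG .
\end{equation}
Moreover,
\begin{equation}\label{G-int}
\iint\chi\,\cG^2\lesssim\iint\chi(D+Y^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $S=|v|_\omega|w|_\omega$ and $X=[v\cdot w]$. The square of the left side of \eqref{align} equals $2S(S-X)$. If $X\geq0$, this is at most $2D$. If $X<0$, then $|X|\leq|Y|$ because $Z\geq0$, so $2S(S-X)\leq4S^2\leq4(D+Y^2)$. This proves \eqref{align}.

With $k$ frozen, the two differences in \eqref{align2} are
\[
[w\cdot(v-kw)]_a-Y_a,\qquad-k^{-1}[v\cdot(v-kw)]_b-Y_b .
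\]
Since $k^{-1}|v|_\omega=|w|_\omega$, they are estimated by (A1) and \eqref{align}. Finally, \eqref{G-int} follows from (A3).
\end{proof}

\subsection{The estimate for the energy and momentum}

\begin{proposition}\label{p:IM}
There is $K_0=K_0(\gamma)$ such that, whenever $K=\ell\ell'\geq K_0$, finite energy solutions of \eqref{kg} satisfy
\begin{equation}\label{IM-avg}
\iint[A][B]-[u_a\cdot u_b]^2+[W][G]\lesssim\bE^2-\bP^2 .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $u\not\equiv0$. By the equation, neither $u_a$ nor $u_b$ vanishes identically, so $[A]$ and $[B]$ are positive. The averages of $A,B,W,G$ are bounded and belong to $L^\infty_tL^1_x$. Let $\Delta=[A][B]-[W]^2$. By \eqref{cons}, \eqref{charges} and \eqref{divcurl},
\begin{equation}\label{upper}
\iint\chi\Delta\lesssim\bE^2-\bP^2 .
\end{equation}

For the lower bound we apply Lemma~\ref{l:frame} with $v=u_a$, $w=u_b$ and $Z=W$. By \eqref{virial} we have $Y=[G]+\frac12[W]_{ab}-[\Phi]_{ab}$. Therefore
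\begin{equation}\label{Delta}
\Delta=D+Y^2+2[W]Y=D+Y^2+2[W][G]+[W][W]_{ab}-2[W][\Phi]_{ab}.
\end{equation}
Only the last two terms can be negative.

\medskip

\emph{A. The term $[W][W]_{ab}$.} Integration by parts gives
\[
\iint\chi[W][W]_{ab}=-\iint\chi[W]_a[W]_b+\frac12\iint\chi''[W]^2,
\]
and the last integral tends to zero as $T\to\infty$. We write
\[
-2[W]_a[W]_b=N-k^{-1}([W]_a+k[W]_b)^2,\qquad N=k^{-1}[W]_a^2+k[W]_b^2 .
\]
The two laws \eqref{cons} give two expressions for the quantity which is squared:
\[
[W]_a+k[W]_b=[W]_a-k[B]_a,\qquad k^{-1}([W]_a+k[W]_b)=[W]_b-k^{-1}[A]_b .
\]
By \eqref{align2} these are $O(\cG/\ell)$ and $O(\cG/\ell')$. Multiplying them, we obtain
\begin{equation}\label{key}
-2[W]_a[W]_b\geq N-CK^{-1}\cG^2 .
\end{equation}
In particular $\chi N$ is integrable.

\medskip

\emph{B. The term $[W][\Phi]_{ab}$.} Integrating by parts twice and using (A1),
\[
\iint\chi[W][\Phi]_{ab}=\iint\chi[W]_{ab}[\Phi]+O_{\ell,\ell'}(T^{-1})\iint\chi[W][\Phi].
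\]
By (A3) we have $[W]_{ab}=\kappa_b*[W]_a=\kappa_a*[W]_b$. Also $|[W]_a|\leq(kN)^{1/2}$ and $|[W]_b|\leq(N/k)^{1/2}$. By (A2), the powers of $k$ can be taken out of the convolutions. Thus, for a normalized rapidly decaying kernel $\tilde\kappa$,
\[
|[W]_{ab}|\lesssim\frac{k^{1/2}}{\ell'}\,\tilde\kappa*N^{1/2},\qquad
|[W]_{ab}|\lesssim\frac{k^{-1/2}}{\ell}\,\tilde\kappa*N^{1/2}.
\]
The product of these bounds yields $\iint\chi[W]_{ab}^2\lesssim K^{-1}\iint\chi N$. Since $[\Phi]^2\leq[W][\Phi]\leq\gamma^{-1}[W][G]$, it follows that
\begin{equation}\label{termB}
\Big|\iint\chi[W][\Phi]_{ab}\Big|\lesssim_\gamma\big(K^{-1/2}+O_{\ell,\ell'}(T^{-1})\big)\iint\chi(N+[W][G]).
\end{equation}

\medskip

We insert \eqref{key} and \eqref{termB} in \eqref{Delta} and use \eqref{G-int}. If $K\geq K_0(\gamma)$ and $T$ is large, then
\[
\iint\chi\Delta\geq\frac14\iint\chi(D+Y^2+N+[W][G])-o(1).
\]
Comparing with \eqref{upper} and letting $T\to\infty$ gives \eqref{IM-avg}.
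\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:morawetz} (i), (ii)]
By Lagrange's identity, the left side of \eqref{IM-avg} dominates a constant multiple of
\[
\int(\omega*\omega)(h)\iint|Q(u,u^h)|^2+|u|^2\Phi(u^h)\,dx\,dt\,dh .
\]
Let $\Pi$ have center $h_0$. The pair $(u,u^{h_0})$ solves \eqref{kg} in $\R^{2n}$ with the potential $\Phi(u^{(1)})+\Phi(u^{(2)})$, which satisfies \eqref{defocus}. Its energy is $2\bE$ and its momentum is $2\bP$. We apply the proposition to this pair, taking $\ell,\ell'$ to be a large fixed multiple of the sides of $\Pi$. Then $\omega*\omega\gtrsim|\Pi|^{-1}$ on $\Pi-h_0$, and \eqref{IM} follows.

For (ii), suppose that $|u(t_n,x_n)|\geq c>0$ with $|t_n|\to\infty$. Since $u$ is bounded and uniformly continuous, $[W][G]$ is bounded below on the unit balls centered at these points. This contradicts \eqref{IM-avg}.
\end{proof}

From now on $K$ is a fixed large constant, and $\ell'=K/\ell$.

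\section{Global Strichartz estimates above the endpoint}\label{s:Lq}

Here we prove \eqref{Lq}. By H\"older's inequality, Proposition~\ref{p:IM} implies
\begin{equation}\label{avg-Lp}
\iint|u|_\omega^{p+3}\leq\iint[|u|^2][|u|^{p+1}]\lesssim\bE^2,
\end{equation}
uniformly in $\ell$.

\subsection{Large exponents}
Take $\ell=1$. If $|u|=r$ at some point, then by \eqref{flux} we have $|u|\geq r/2$ on a square of side $cr^2/\bE\leq1$ around it. Hence $|u|^6\lesssim\bE^2|u|_\omega^2$. Together with \eqref{avg-Lp} and the $L^\infty$ bound, this proves \eqref{Lq} for $q\geq3(p+3)$.

\subsection{A decomposition along the characteristic hyperbola}
Let $\theta\in C_c^\infty((\frac12,2))$ equal $1$ near $1$, and let $\sum_j\psi(2^{-j}\cdot)=1$ be a smooth dyadic partition of $\R\setminus\{0\}$. The equation gives
\begin{equation}\label{decomp}
u=\sum_{j\in\Z}P_ju+\mu(D_aD_b)(|u|^{p-1}u),
\end{equation}
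where $D_a=-i\partial_a$, $D_b=-i\partial_b$, and
\[
P_j=\psi(2^{-j}D_a)\theta(D_aD_b),\qquad\mu(s)=\frac{1-\theta(s)}{s-1}.
\]
The symbol $\mu(\alpha\beta)$ stays bounded under repeated application of $\alpha\partial_\alpha$ and $\beta\partial_\beta$. By the Marcinkiewicz theorem \cite[Chapter IV]{Stein}, it is therefore a multiplier on $L^q(\R^2)$ for $1<q<\infty$.

The symbol of $P_j$ is a fixed function of $(2^{-j}\alpha,2^j\beta)$, compactly supported away from the axes. Hence, for the average with $\ell=2^{-j}$,
\begin{equation}\label{Pj}
|P_j(\ell\partial_a)^mg|+|P_j(\ell'\partial_b)^mg|\lesssim[|g|],\qquad m=-1,0,1 .
\end{equation}
By \eqref{flux} we have $[A]\lesssim\bE/\ell$ and $[B]\lesssim\bE/\ell'$. Combining \eqref{Pj} with these bounds, with \eqref{avg-Lp} and with the conservation of energy, we get
\begin{equation}\label{uj}
\|P_ju\|_{L^{p+3}}^{p+3}\lesssim\bE^2,\qquad
\|P_ju\|_{L^\infty}^2\lesssim2^{-|j|}\bE,\qquad
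\|P_ju\|_{L^\infty_tL^2_x}^2\lesssim2^{-2|j|}\bE .
\end{equation}
For $q>p+3$ we interpolate between the first two bounds and sum in $j$. This yields
\[
\|u\|_{L^q}^q\lesssim C(\bE)\bE^2+\|u\|_{L^{pq}}^{pq}.
\]
After finitely many iterations the exponent on the right exceeds $3(p+3)$. This completes the proof of Theorem~\ref{t:morawetz}.

\section{Almost conservation laws for the cubic problem}\label{s:higher}

To reach the endpoint $q=6$ in the cubic case, we need decay in $j$ in the first bound of \eqref{uj}. This requires conservation laws which give more weight to high frequencies. In this section and the next, $u\not\equiv0$ solves \eqref{kg3} with smooth compactly supported data, and $f(u)=u+u^3$. The bounds \eqref{main-L6} and \eqref{main-H2} extend to general data by approximation.

\subsection{An approximate B\"acklund transform}
Let $0\leq\delta\leq c(1+\bE)^{-2}$, with $c$ small. We define $z$, $\vp$ and $y$ by
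\begin{equation}\label{backlund}
\delta z_a+z+\delta^2z^3=u_a,\qquad\vp=\delta z,\qquad y=u-\vp .
\end{equation}
For $\delta=0$ this means $z=u_a$ and $y=u$. For $\delta>0$, $z$ is the unique bounded solution on each line $b=\mathrm{const}$. It is the limit of the solutions which vanish at $a=-n$. One may think of $y$ and $\vp$ as the parts of $u$ with frequency in $a$ below and above $\delta^{-1}$.

For $\delta>0$, let
\[
\mathcal Kg(a,b)=\delta^{-1}\int_0^\infty e^{-s/\delta}g(a-s,b)\,ds .
\]
A bounded solution of $\delta v_a+mv=g$ with $m\geq1$ satisfies $|v|\leq\mathcal K|g|$. Thus $|z|\leq\mathcal K|u_a|$, and \eqref{flux} gives
\begin{equation}\label{small}
\eta^2:=\|\vp\|_{L^\infty}^2\lesssim\delta\bE,\qquad\eta\,(1+\|u\|_{L^\infty}+\|y\|_{L^\infty})\leq1 .
\end{equation}
Taking difference quotients shows that $z_b$ is the bounded solution of
\[
\delta z_{ab}+f'(\vp)z_b=-f(u).
\]
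We define the defect $\varepsilon$ by the second equation in the system
\begin{equation}\label{dirac}
y_a=z+\delta^2z^3,\qquad z_b=-f(y)+\varepsilon .
\end{equation}
Since $\delta y_a=f(\vp)$, the algebraic identity
\[
f'(\vp)f(y)+f'(y)f(\vp)-f(y+\vp)=3\vp^2y^2(y+\vp)
\]
shows that the defect is quintic:
\begin{equation}\label{defect}
\delta\varepsilon_a+f'(\vp)\varepsilon=3\vp^2y^2u .
\end{equation}
For $\delta=0$ we have $\varepsilon=0$.

\subsection{The density-flux identities}
Define
\begin{align*}
\mathcal A&=z_a^2+\tfrac32z^4+\delta^2z^6,&\mathcal W_1&=\mathcal W_2+3y^2z^2-2\delta y^3z^3,\\
\mathcal B&=y^2+\tfrac12y^4,&\mathcal W_2&=z^2+\tfrac12\delta^2z^4 .
\end{align*}

\begin{lemma}
These functions satisfy \eqref{balance}, with
\begin{equation}\label{sources}
\sigma_2=2y_a\varepsilon,\qquad
\sigma_1=\begin{cases}-\delta^{-2}(1+\delta\partial_a)\sigma_2,&\delta>0,\\ -6u^3z^3,&\delta=0.\end{cases}
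\end{equation}
\end{lemma}

\begin{proof}
The second law follows from \eqref{dirac}, since $\partial_b\mathcal W_2=2y_az_b$ and $\partial_a\mathcal B=2y_af(y)$. Expanding $A=u_a^2$ and $W=u^2+\frac12u^4$ by means of \eqref{backlund}, we find
\[
A=(1+\delta\partial_a)\mathcal W_2+\delta^2\mathcal A,\qquad
W=(1+\delta\partial_a)\mathcal B+\delta^2\mathcal W_1 .
\]
For $\delta>0$ the first law now follows from $A_b+W_a=0$. For $\delta=0$ it is a direct computation, using $z_b=-f(u)$ and $z_{ab}=-f'(u)z$.
\end{proof}

When $\delta=0$ the first density defines a second order energy,
\begin{equation}\label{H}
\bH(t)=\int u_{aa}^2+\tfrac32u_a^4+(1+3u^2)u_a^2\,dx,\qquad\frac{d\bH}{dt}=-6\int u^3u_a^3\,dx .
\end{equation}
Here $|\bH'|\leq C(\bE)\bH^{1/2}$, so $\bH=O(\la t\ra^2)$. When $\delta>0$, the functions $y,z$ are bounded, and $y,z,z_a\in L^\infty_tL^2_x$. In both cases \eqref{divcurl} applies, and the weighted integrals below converge.

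\subsection{A second interaction Morawetz inequality}
Let $Z=zy_a=z^2+\delta^2z^4$, so that $z^2\leq\mathcal W_2\leq Z\leq2z^2$. From \eqref{dirac} we compute
\begin{equation}\label{g12}
Z_a+\partial_b(z_a^2)=2z_ag_1,\qquad Z_b+2yz=g_2,
\end{equation}
where
\[
g_1=\varepsilon_a+\delta^2z^3-3y^2y_a,\qquad g_2=(2z+4\delta^2z^3)(\varepsilon-y^3)-4\delta^2yz^3 .
\]
The error terms will have degree at least eight. We collect them in
\begin{equation}\label{R}
\cR=[y^2][y^2z^4]+\ell^{-2}\big([y^2][g_1^2]+[g_2]^2\big)+\ell^2\delta^4[z_a^2][z^6]
+\delta[z^2][|yz|^3]+\delta^2[yz^3]^2 .
\end{equation}
We also set
\[
U=2[yz],\qquad\Theta=[y^2][yz^3]-[Z]U .
\]

\begin{proposition}\label{p:IM2}
Let $\Delta=[\mathcal A][\mathcal B]-[\mathcal W_1][\mathcal W_2]$. If $K$ is a large absolute constant, then
\begin{equation}\label{IM2}
\iint\chi[y^2][z^4]\lesssim\Big|\iint\chi\Delta\Big|+\iint\chi_1|\Theta|+\iint\chi\cR .
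\end{equation}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{l:frame} with $v=z_a$, $w=-y$ and the above $Z$. Since $-yz_a=Z-(yz)_a$, we have $Y=-\frac12U_a$. Thus
\[
[z_a^2][y^2]-[Z]^2=D+Y^2-[Z]U_a .
\]
Using $\mathcal B\geq y^2$ and $0\leq\mathcal W_2\leq Z$, we get
\begin{equation}\label{D1}
\Delta\geq D+Y^2-[Z]U_a+[y^2][\tfrac32z^4+\delta^2z^6]-3[Z][y^2z^2]-C\cR .
\end{equation}

\medskip

\emph{A. The sextic terms.} By the definition of $Y$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{Z}
[Z]\leq k[y^2]+|Y|,\qquad[y^2z^2]\leq|y|_\omega|yz^2|_\omega\leq\cR^{1/2}.
\end{equation}
With $k$ frozen we also have the identity
\[
3ky^2z^2=z^4+\delta^2z^6-(yz^3)_a+3yz^2(z_a+ky).
\]
We average it, multiply by $[y^2]$, and estimate the last term by \eqref{align}. Together with \eqref{Z} this gives
\[
3[Z][y^2z^2]\leq[y^2][z^4+\delta^2z^6]-[y^2][yz^3]_a+C\cG\cR^{1/2}.
\]
We insert this in \eqref{D1}. Since $[y^2]_a=U+2\delta^2[yz^3]$, we arrive at
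\begin{equation}\label{D2}
\Delta\geq\Theta_a+D+Y^2+\tfrac12[y^2][z^4]+[Z]_aU-U[yz^3]-C(\cG\cR^{1/2}+\cR).
\end{equation}

\medskip

\emph{B. The term $[Z]_aU$.} We argue as for \eqref{key}, starting from
\[
2[Z]_aU\geq kU^2-k^{-1}([Z]_a-kU)^2 .
\]
The formula for $[y^2]_a$ and the identities \eqref{g12} give
\begin{align*}
[Z]_a-kU&=[Z]_a-k[y^2]_a+2k\delta^2[yz^3],\\
k^{-1}([Z]_a-kU)&=[Z]_b-k^{-1}[z_a^2]_b+2k^{-1}[z_ag_1]-[g_2].
\end{align*}
Here $k|[yz^3]|\leq|z_a|_\omega|z^3|_\omega$ and $k^{-1}|[z_ag_1]|\leq|y|_\omega|g_1|_\omega$. By \eqref{align2} and \eqref{R}, the first expression is $O(\ell^{-1}(\cG+\cR^{1/2}))$ and the second is $O(\ell(K^{-1}\cG+\cR^{1/2}))$. Hence
\begin{equation}\label{D3}
[Z]_aU\geq\tfrac12kU^2-C(K^{-1}\cG^2+\cG\cR^{1/2}+\cR).
\end{equation}

\medskip

\emph{C. The term $U[yz^3]$.} We claim that
\[
|U|\,[Z]^{1/2}\lesssim|y|_\omega(k^{1/2}|U|+|Y|).
\]
This is clear if $[Z]\leq2k[y^2]$. Otherwise $[Z]\leq2|Y|$ by \eqref{Z}, and we use $|U|\leq2|y|_\omega[Z]^{1/2}$. Since $|[yz^3]|\leq[Z]^{1/2}|yz^2|_\omega$, the claim yields
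\begin{equation}\label{D4}
|U[yz^3]|\leq\tfrac12kU^2+C(\cG\cR^{1/2}+\cR).
\end{equation}

\medskip

From \eqref{D2}, \eqref{D3} and \eqref{D4} we obtain
\[
\Delta\geq\Theta_a+D+Y^2+\tfrac12[y^2][z^4]-CK^{-1}\cG^2-CK\cR .
\]
We integrate against $\chi$, and absorb the $\cG^2$ term using \eqref{G-int}.
\end{proof}

\section{The global bounds for the cubic problem}\label{s:cubic}

We use Proposition~\ref{p:IM2} twice: with $\delta=\ell$ for the $L^6$ bound, and then with $\delta=0$ for the $H^2$ bound.

\subsection{The \texorpdfstring{$L^6$}{L6} bound}
In this subsection $\|\cdot\|_q$ is the norm of $L^q(\chi\,dx\,dt)$, for a fixed $T\geq1$. We must bound the finite number $L=\|u\|_6$ independently of $T$.

\begin{lemma}\label{l:high}
If $2^{-|j|}\leq c(1+\bE)^{-2}$, then
\begin{equation}\label{high}
\|P_ju\|_6^6\lesssim2^{-2|j|}\bE^2+2^{-|j|}\bE L^6 .
\end{equation}
\end{lemma}

\begin{proof}
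The reflection $x\to-x$ exchanges $a$ and $b$, and the only properties of $P_j$ we use are \eqref{Pj} and \eqref{uj}. So we may assume $j>0$. We take $\delta=\ell=2^{-j}$.

If $T<\ell+\ell'$, then $T\lesssim2^j$, and \eqref{uj} gives $\|P_ju\|_6^6\lesssim2^{-3j}\bE^3$, which suffices. Assume now that $T\geq\ell+\ell'$.

Since $\delta y_a+(1+\vp^2)y=(1+\vp^2)u$, we have $|y|\leq2\mathcal K|u|$. Hence $\|y\|_6+\|\vp\|_6\lesssim L$. Likewise, \eqref{defect} and \eqref{small} imply
\begin{equation}\label{e-bd}
\|\varepsilon\|_{6/5}\lesssim L^5,\qquad\|\varepsilon\|_2\lesssim L^3,\qquad
\|\varepsilon\|_3+\|\delta\varepsilon_a\|_3\lesssim\eta L^2 .
\end{equation}
From $|z|\leq\mathcal K|u_a|$ and $|\vp_a|\leq|u_a|+2|z|$ we also get
\begin{equation}\label{en-bd}
\sup_t\int\vp_a^2+z^2+y^2+y^4\,dx+\sup_b\int\vp_a^2\,da\lesssim\bE .
\end{equation}
We now multiply \eqref{IM2} by $\delta^4$ and estimate the three terms on its right side.

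\medskip

\emph{A. The determinant.} By \eqref{small}, $\delta^2(\mathcal A+|\mathcal W_1|)\lesssim\vp_a^2+z^2+y^2$. So \eqref{en-bd} gives $m_1\lesssim\delta^{-2}\bE$ and $m_2\lesssim\bE$. By \eqref{sources}, (A1) and \eqref{e-bd},
\[
\delta^2\|[\sigma_1]\|_1+\|[\sigma_2]\|_1\lesssim\delta^{-1}\|\vp\|_6\|\varepsilon\|_{6/5}\lesssim\delta^{-1}L^6 .
\]
Thus \eqref{divcurl} yields $\delta^4|\iint\chi\Delta|\lesssim\delta^2\bE^2+\delta\bE L^6$.

\medskip

\emph{B. The term $\Theta$.} By \eqref{small},
\[
\delta^4|\Theta|\lesssim\delta\big([y^2][|y\vp^3|]+[\vp^2][|y\vp|]\big)\lesssim\delta\eta^2[y^2+\vp^2].
\]
Its integral against $\chi_1$ is $O(\delta^2\bE^2)$.

\medskip

\emph{C. The error $\cR$.} We have
\[
\delta^4\cR=[y^2][y^2\vp^4]+[y^2][(\delta g_1)^2]+[\delta g_2]^2+\delta^2[\vp_a^2][\vp^6]+[\vp^2][|y\vp|^3]+[y\vp^3]^2,
\]
where
\[
|\delta g_1|\lesssim|\delta\varepsilon_a|+|\vp|(\vp^2+y^2),\qquad
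|\delta g_2|\lesssim|\vp|(|\varepsilon|+|y|^3+|y|\vp^2).
\]
By \eqref{e-bd}, $\|\delta g_1\|_3\lesssim\eta L^2$ and $\|\delta g_2\|_2\lesssim\eta L^3$. By \eqref{en-bd}, $\delta^2[\vp_a^2]\lesssim\delta\bE$. In the other three terms we place two factors $\vp$ in $L^\infty$. H\"older's inequality and $\eta^2\lesssim\delta\bE$ then give $\delta^4\iint\chi\cR\lesssim\delta\bE L^6$.

\medskip

Altogether,
\begin{equation}\label{yphi}
\iint\chi[y^2][\vp^4]\lesssim\delta^2\bE^2+\delta\bE L^6 .
\end{equation}
To return to $u$, observe that
\[
u=(1+\delta\partial_a)y-\vp^3,\qquad\delta u_a=\delta\vp_a+f(\vp).
\]
By \eqref{Pj}, these imply $|P_ju|\lesssim[|y|]+\eta^2[|\vp|]$ and $|P_ju|\lesssim[|\vp|]$. Therefore
\[
|P_ju|^6\lesssim[y^2][\vp^4]+\eta^4[\vp^6],
\]
and \eqref{high} follows from \eqref{yphi}.
\end{proof}

\begin{proof}[Proof of \eqref{main-L6}]
Choose $J$ so that $2^J$ is a large multiple of $(1+\bE)^2$. In \eqref{decomp} we use \eqref{uj} for $|j|\leq J$, and Lemma~\ref{l:high} for $|j|>J$. This gives
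\[
L\lesssim J\bE^{1/3}+(2^{-J}\bE)^{1/6}L+\|u\|_{L^{18}_{t,x}}^3 .
\]
The middle term is absorbed on the left, and the last one is bounded by \eqref{Lq}. We conclude by letting $T\to\infty$.
\end{proof}

\subsection{The \texorpdfstring{$H^2$}{H2} bound}
Now $\delta=0$, so that $y=u$ and $z=u_a$. The scale $\ell\leq1$ will be chosen small in terms of $\bE$, and $T\geq\ell+\ell'$. The constants below do not depend on $\ell$ or $T$. Set
\[
\Sigma=\iint\chi|uz|^3<\infty,\qquad\bH_*=\bH(0)+\Sigma .
\]
The weight $\chi$ is decreasing in $|t|$, and $\int_{|s|>|t|}\chi_1\,ds\lesssim\chi(t)$. So \eqref{H} implies
\begin{equation}\label{Hstar}
\sup_t\chi\bH+\int\chi_1\bH\,dt\lesssim\bH_* .
\end{equation}

\medskip

\emph{A. The Morawetz bound.} We claim that
\begin{equation}\label{H2-IM}
\iint\chi[u^2][z^4]\leq C(\bE)(\bH_*+\ell^{-4}).
\end{equation}
By \eqref{divcurl} and \eqref{Hstar}, the first term on the right of \eqref{IM2} is $O(\bE\bH_*)$. The second is at most $C(\bE)\bH_*$, because $|\Theta|\leq C(\bE)[|z|^3]$ and $\int|z|^3dx\leq\bH$.

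For the third term we have $g_1=-3u^2z$ and $g_2=-2u^3z$. Hence, for any $\tau\in(0,1)$,
\[
\cR\lesssim[u^2][u^2z^4+\ell^{-2}u^4z^2]
\lesssim\tau^2[u^2][z^4]+C(\bE)[1_{\{|u|>\tau\}}z^4]+C(\bE)\tau^{-2}\ell^{-4}[u^6].
\]
We fix $\tau$ as a small absolute constant, so that the first term is absorbed in \eqref{IM2}. The last term is controlled by \eqref{main-L6}. If $\|u(t)\|_{L^\infty}>\tau$, then $\int u^6dx\gtrsim\tau^8/\bE$ by H\"older continuity. By \eqref{main-L6}, the set of such times has measure at most $C(\bE)$. In view of \eqref{Hstar}, the middle term therefore contributes at most $C(\bE)\bH_*$. This proves \eqref{H2-IM}.

\medskip

\emph{B. The source term.} Next we show that
\begin{equation}\label{Sigma}
\Sigma\lesssim\ell\iint\chi[u^2][z^4]+C(\bE)\ell^{-3}.
\end{equation}
We tile the $(a,b)$ plane by rectangles $I\times I'$ with sides $\ell,\ell'$, and we denote mean values by $\la\cdot\ra_I$ and $\la\cdot\ra_{I\times I'}$. On a unit interval we have the Gagliardo--Nirenberg inequality
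\[
\|v\|_{L^{12}}^3\lesssim\|v\|_{L^2}^2(\|v'\|_{L^4}+\|v\|_{L^2}).
\]
Rescaling it, and using the inequalities of H\"older and Young, we get for each $b\in I'$
\[
\la|uz|^3\ra_I\lesssim\ell\la u^2\ra_I\la z^4\ra_I+\la u^2\ra_I^{3/2}\la z^4\ra_I^{3/4}
\lesssim\ell\la u^2\ra_I\la z^4\ra_I+\ell^{-3}\la u^6\ra_I .
\]
Since $z_b=-f(u)$ and $\ell'=K/\ell$, we also have
\[
\sup_{b\in I'}\la z^4\ra_I\lesssim\la z^4\ra_{I\times I'}+C(\bE)\ell^{-4}\la u^4\ra_{I\times I'}.
\]
Averaging in $b$, we obtain
\[
\la|uz|^3\ra_{I\times I'}\lesssim\ell\la u^2\ra_{I\times I'}\la z^4\ra_{I\times I'}+C(\bE)\ell^{-3}\la u^6\ra_{I\times I'}.
\]
On each rectangle $\chi$ is comparable to a constant, and $\la g\ra_{I\times I'}\lesssim[g]$ for $g\geq0$. Summing over the rectangles and using \eqref{main-L6} gives \eqref{Sigma}.

\medskip

\emph{C. Conclusion.} By \eqref{H2-IM} and \eqref{Sigma},
\[
\Sigma\leq C(\bE)\big(\ell\,\bH(0)+\ell\,\Sigma+\ell^{-3}\big).
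\]
We choose $\ell=(2C(\bE))^{-1}$ and let $T\to\infty$. It follows that
\[
\iint|uu_a|^3\leq\bH(0)+C(\bE),\qquad\sup_t\bH(t)\leq7\bH(0)+C(\bE).
\]
The same holds with $a$ and $b$ exchanged. Finally,
\[
u_{aa}=2\partial_xu_a-f(u),\qquad u_{bb}=-2\partial_xu_b-f(u),
\]
and $\int u_a^4\,dx\lesssim\bE^{3/2}\|\partial_xu_a\|_{L^2}$, with the same bound for $u_b$. So the sum of the two second order energies is comparable to $\|(u,u_t)\|_{H^2\times H^1}^2$, up to an additive term $C(\bE)$. This proves \eqref{main-H2}, and completes the proof of Theorem~\ref{t:main}.

\section{General dispersion relations}

For the proof of Theorem~\ref{t:general} it is enough to average in space. Given $h_0\in\R$ and a large constant $R$, depending only on $\lambda$, we now set
\[
[g]=\omega*g,\qquad\omega(x)=\frac1{2R}\Big(\omega_0\Big(\frac xR\Big)+\omega_0\Big(\frac{x-h_0}R\Big)\Big),\qquad w=\omega*\omega(-\,\cdot).
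\]
The even function $w$ is comparable to the sum of the translates of $R^{-1}\la h/R\ra^{-10}$ by $0$ and $\pm h_0$. It satisfies $|w'|\lesssim R^{-1}w$, and $\hat w$ is supported in $[-1,1]$.

\subsection{The interaction Morawetz identity}
Let $M$, $P$, $J$, $S$ be the bilinear forms in $(u,\bar u)$ with the respective symbols
\[
1,\qquad\frac{\xi+\eta}2,\qquad g(\xi,\eta)=\frac{\lambda(\xi)-\lambda(\eta)}{\xi-\eta},\qquad\frac{\xi+\eta}2\,g(\xi,\eta).
\]
The conservation laws for mass and momentum are
\[
M_t+J_x=0,\qquad P_t+\Big(S+\frac{p-1}{p+1}|u|^{p+1}\Big)_x=0 .
\]
Therefore
\begin{equation}\label{gen-IM}
\frac d{dt}\iint_{x<x'}[M](x)[P](x')\,dx\,dx'=\mathbf J^4+\frac{p-1}{p+1}\int[|u|^2][|u|^{p+1}]\,dx,
\end{equation}
where
\[
\mathbf J^4=\int[M][S]-[J][P]\,dx .
\]
Only pairs $u_k,u_{k'}$ with $|k-k'|\lesssim1$ contribute to $[P]$, so $\|[P]\|_{L^1}\lesssim\|u\|_{H^{1/2}}^2$. Hence the functional in \eqref{gen-IM} is bounded by the right side of \eqref{gen-bd}. Parseval's identity for Fourier series gives $\sum_k|u_k|^2\lesssim_R[|u|^2]$, so the last term in \eqref{gen-IM} controls $\sum_k\|u_k\|_{L^{p+3}_x}^{p+3}$. Since $w\gtrsim_R1$ on $[h_0,h_0+1]$, the theorem reduces to the following fixed time estimate.

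\subsection{Positivity of the quartic term}

\begin{lemma}
If $R$ is large enough, then
\[
\mathbf J^4\approx\int w(h)\|Q_\lambda(u(\cdot+h),\bar u)\|_{L^2_x}^2\,dh .
\]
\end{lemma}

\begin{proof}
On the set $\xi_1-\xi_2+\xi_3-\xi_4=0$, let $\zeta=\xi_1-\xi_4=\xi_2-\xi_3$. After symmetrization, the symbol of $\mathbf J^4$ is a positive multiple of
\[
\hat w(\xi_1-\xi_2)\,\zeta\,\big(g(\xi_1,\xi_2)-g(\xi_3,\xi_4)\big)
=\hat w(\xi_1-\xi_2)\,\frac{\zeta^2}{\xi_1-\xi_2}\int_{\xi_2}^{\xi_1}m_\zeta(\xi)\,d\xi,
\]
where $m_\zeta(\xi)=\int_0^1\lambda''(\xi-s\zeta)\,ds$. By \eqref{convex}, $|\partial^jm_\zeta|\leq C_jm_\zeta$ uniformly in $\zeta$. So we may write
\[
\frac1{\xi_1-\xi_2}\int_{\xi_2}^{\xi_1}m_\zeta\,d\xi
=\sqrt{m_\zeta(\xi_1)m_\zeta(\xi_2)}\,\big(1+(\xi_1-\xi_2)r_\zeta(\xi_1,\xi_2)\big),
\]
where $r_\zeta$ and its derivatives are uniformly bounded for $|\xi_1-\xi_2|\leq2$. Define $q_\zeta(h)$ by
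\[
\hat q_\zeta(\xi)=\zeta\sqrt{m_\zeta(\xi)}\,\hat u(\xi)\overline{\hat u(\xi-\zeta)} .
\]
Up to a constant, $q_\zeta(h)$ is the Fourier transform of $Q_\lambda(u(\cdot+h),\bar u)$ at frequency $\zeta$. Then
\[
\mathbf J^4=c\iiint\hat w(\xi_1-\xi_2)\big(1+(\xi_1-\xi_2)r_\zeta\big)\hat q_\zeta(\xi_1)\overline{\hat q_\zeta(\xi_2)}\,d\xi_1\,d\xi_2\,d\zeta .
\]
The term $1$ contributes a positive multiple of $\iint w|q_\zeta|^2dh\,d\zeta$. By Plancherel's theorem this is the desired quantity.

For the other term, we cut off $r_\zeta$ and expand it in a Fourier series in $\xi_1-\xi_2$. On the support of $\hat w$ this gives a rapidly convergent sum of products $c_n(\xi_1)\overline{d_n(\xi_2)}$ of symbols with bounded derivatives. Each product contributes a constant multiple of
\[
\int w'\;c_n(D)q_\zeta\;\overline{d_n(D)q_\zeta}\,dh .
\]
By the Leibniz rule and duality, a multiplier with five bounded derivatives is bounded on $L^2(\la h/R\ra^{-10}dh)$, uniformly for $R\geq1$. By translation invariance it is also bounded on $L^2(w\,dh)$. Since $|w'|\lesssim R^{-1}w$, the total contribution of $r_\zeta$ is $O(R^{-1})\iint w|q_\zeta|^2dh\,d\zeta$, which is absorbed when $R$ is large.
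\end{proof}

Integrating \eqref{gen-IM} in time completes the proof of Theorem~\ref{t:general}.

\end{document}
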